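\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{rk}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Zb}{\breve{\mathbb Z}_p}
\newcommand{\G}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sA}{\mathsf A}
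\newcommand{\sB}{\mathsf B}
\newcommand{\sW}{\mathsf W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\scn}{\mathrm{sc}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\pr}[2]{\langle #1,#2^\vee\rangle}

\title[Vogan--Zuckerman vanishing modulo $p$]{A Vogan--Zuckerman vanishing theorem modulo $p$ for abelian-type Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a vanishing range for the mod $p$ cohomology of abelian-type Shimura varieties, compact or not, with hyperspecial level at $p$ and coefficients in an arbitrary Serre weight. The range is given by the formula of Vogan and Zuckerman, with the walls through the highest weight replaced by the affine walls near it.
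\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper bounds the degrees in which an abelian-type Shimura variety with hyperspecial level at $p$ can have cohomology with coefficients in a given irreducible mod $p$ representation of the level group.

Let $(G,X)$ be a Shimura datum, $K$ a neat level, and $\Sh_K$ the complex Shimura variety, of dimension $d$. Let $\Phi_\mu$ be the set of the $d$ roots that pair to $1$ with a Hodge cocharacter $\mu$, and let $\sW$ be the Weyl group. If $\Sh_K$ is compact and $V_\lambda$ is the complex representation of highest weight $\lambda$, the classification of Vogan and Zuckerman \cite{VZ84} gives
\begin{equation}\label{eq-vz}
H^i(\Sh_K,V_\lambda)=0\quad\text{for}\quad i<d-\max_{w\in\sW}\#\{\alpha\in\Phi_\mu:\pr{w\lambda}{\alpha}=0\}.
\end{equation}
The proof rests on unitary representations and says nothing about torsion.

For $p$-torsion coefficients, Lan and Suh \cite{LS12,LS13} proved vanishing below the middle degree for PEL-type varieties, when $\lambda$ is sufficiently regular and small compared with $p$. Such weights lie in the lowest alcove. Their tool is the log de Rham cohomology of canonical extensions on integral toroidal compactifications. These extensions were later constructed for Hodge type by Madapusi \cite{Mad19} and for abelian type by Wu \cite{Wu26}. Beyond the lowest alcove, Ortiz \cite{Ort26} proved a generic concentration theorem for compact $U(2,1)$ Shimura surfaces, and took the analogous statement for $\mathrm{GSp}_4$ as a hypothesis. The theorems of Caraiani--Scholze \cite{CS17} and Yang--Zhu \cite{YZ25} are of a different kind: they localize at a Hecke eigensystem that is generic at a prime other than $p$. We prove a form of \eqref{eq-vz} modulo $p$ that covers all alcoves and all degrees of singularity of the weight, with no localization and no compactness assumption.

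Here is the setting. Let $(G,X)$ be of abelian type, and let $K=K_pK^p$ be neat with $K_p=\G(\Z_p)$ for a reductive model $\G$ over $\Z_{(p)}$. Put $k=\overline{\F}_p$ and $n=\dim G^{\ad}$. We identify the root data over $\mathbb C$ and over $k$ by any isomorphism $\mathbb C\cong\overline{\Q}_p$. Let $\G^c$ be the quotient of $\G$ by the anti-cuspidal part of its connected center, as in \cite{Wu26}.

A \emph{Serre weight} is an irreducible $k$-representation $\sigma$ of $\G^c(\F_p)$. It defines a local system on $\Sh_K$. Its pullback to the simply connected group $\G^{\scn}(\F_p)$ is the simple module $L(\lambda)$ for a unique $p$-restricted weight $\lambda$, which we call the \emph{type} of $\sigma$. For any weight $\lambda$ and any $\delta\geq0$, put
\[
c_\delta(\lambda)=\max_{w\in\sW}\#\bigl\{\alpha\in\Phi_\mu:\ \pr{w(\lambda+\rho)}{\alpha}\in[-\delta,\delta]+p\Z\bigr\}.
\]

\begin{thmA}[See Theorem \ref{thm-main}]
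Let $\sigma$ be a Serre weight of type $\lambda$, and let $c=c_\delta(\lambda)$ with $\delta=21n^4$. Then
\[
H^i(\Sh_K,\sigma)=0\ \text{ for } i<d-c,\qquad H^i_c(\Sh_K,\sigma)=0\ \text{ for } i>d+c.
\]
\end{thmA}

The constant $\delta$ depends neither on $p$ nor on $K^p$. We have not optimized it, and the statement is empty for $p\leq2\delta$. One has $c=0$ for all but a proportion $O(1/p)$ of the Serre weights. For a Siegel variety, with $\lambda+\rho=(x_1,\dots,x_g)$, the integer $c$ is the maximum, over signs $\epsilon_a$, of the number of pairs $a\leq b$ such that $\epsilon_ax_a+\epsilon_bx_b$ is within $\delta$ of a multiple of $p$. The bound is attained in examples with $0<c<d$ (Remark \ref{rk-sharp}).

There are consequences for integral cohomology, and for constant coefficients at level $p$. Write $|\lambda|=\max_\alpha|\pr{\lambda}{\alpha}|$, where $\alpha$ runs over all roots.

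\begin{thmB}[See Corollaries \ref{cor-int} and \ref{cor-betti}]\leavevmode
\begin{enumerate}
\item Let $N\geq n^2$ be an integer, let $\lambda$ be dominant with $|\lambda|\leq Np$, and let $c=c_{20n^2N}(\lambda)$. Let $\Lambda$ be a $\G^c$-stable $W(k)$-lattice in the irreducible representation of highest weight $\lambda$. Then $H^i(\Sh_K,\Lambda)$ vanishes for $i<d-c$ and is torsion free for $i=d-c$.
\item Fix $K$ and let $p$ vary. Let $\Sh_K(p)\to\Sh_K$ be the $\G^c(\F_p)$-cover of principal level $p$. For $1\leq j\leq d$, let $r_j\geq1$ be the least rank of a set of $j$ elements of $\Phi_\mu$. Then
\[
\dim H^{d-j}(\Sh_K(p),\F_p)=O\bigl(p^{-r_j}\cdot\#\G^c(\F_p)\bigr).
\]
\end{enumerate}
\end{thmB}

\subsubsection*{Idea of proof}
Vanishing in low degrees passes from a normal subgroup to the whole group, which reduces us to Hodge type. It also passes from de Rham to \'etale cohomology, by the semicontinuity argument of Bhatt--Morrow--Scholze \cite{BMS18}. So the main point is the following statement about the special fiber $S$ of a toroidal compactification.

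\begin{thmC}[Theorem \ref{thm-dr}]
Suppose that $(G,X)$ is of Hodge type with $G^{\ad}$ simple over $\Q$. Let $N\geq n^2$ and $|\lambda|\leq Np$. The log de Rham cohomology of $S$ with coefficients in the canonical extension of $L(\lambda)$ vanishes in degrees less than $d-c_{20n^2N}(\lambda)$, where $c$ is now computed with the Frobenius conjugate of $\mu$.
\end{thmC}

Let $\cK$ be the log canonical bundle of $S$. We first prove a Kodaira-type theorem for arbitrary automorphic bundles, with a threshold that is linear in their weights (Proposition \ref{prop-kodaira}). It shows that our de Rham complex has no cohomology below degree $d$ after a twist by $\cK^{-pa}$, with $a$ independent of $p$. This leaves one question.
\begin{itemize}
\item \textbf{Q:} How many degrees are lost when the twist is removed?
\end{itemize}
The conjugate filtration reduces the de Rham torsor to a parabolic subgroup $Q=MU$, and the $p$-curvature is the action of $\fu=\operatorname{Lie}U$. It follows that every de Rham class of $V$ lifts to a class of the Lie algebra complex $C^\bullet(\fu,V)$. This complex splits according to infinitesimal characters of $M$. We introduce the twist one power at a time, by tensoring with a fixed representation of $G$. Each attempt either succeeds, or costs one degree and moves the infinitesimal character across an affine wall belonging to a root of $\fu$. The motion is monotone and of bounded length. Hence each wall is crossed at most once, and only walls near the starting point are reached.

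Trading a line bundle for a translation functor is an idea of Beilinson--Bernstein \cite{BB81}. Lan and Pan \cite{LP26} combined it with a Kodaira-type theorem and geometric Sen theory to study rational completed cohomology at sufficiently regular infinitesimal characters, and they suggested that there should be refinements for each degree. Our strategy is a characteristic $p$ counterpart of theirs, in which $p$-curvature takes the place of the Sen operator. The $p$-curvature complex is taken from Ogus \cite{Ogu04}. The proof of the Kodaira-type theorem borrows from Deligne--Illusie \cite{DI87}, Hara \cite{Har98} and Arapura \cite{Ara04}.

\subsubsection*{Structure of the paper}
Section \ref{sec-rep} is pure representation theory. We list standard facts in \S\ref{ss-facts}, construct resolutions with controlled weights in \S\ref{ss-res}, decompose the Lie algebra complex in \S\ref{ss-lie}, and count walls in \S\ref{ss-walls}.

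Section \ref{sec-geom} applies this to Shimura varieties. After recalling the geometry in \S\ref{ss-hodge}, we prove Theorem C in \S\S\ref{ss-kodaira}--\ref{ss-dr}. We pass to Betti cohomology in \S\ref{ss-comp}; this is the only step that relies on the recent preprints \cite{IKY23,Ino25a,Ino25b,DDY26}. Theorems A and B are proved in \S\ref{ss-ab} and \S\ref{ss-cons}.

\subsection*{Notation and conventions}
\begin{itemize}
\item Modules over algebraic groups are finite dimensional. The exception is $D^b(Q)$, which denotes the bounded derived category of all rational $Q$-modules.
\item We write $X^*$ for the characters of a maximal torus and $\Phi$ for the roots. For a module $Y$, we let $|Y|$ be the maximum of $|\kappa|$ over its weights $\kappa$. Thus $|Y^*|=|Y|$ and $|Y\otimes Y'|\leq|Y|+|Y'|$.
\item For $\Psi\subset\Phi$, we define $c_\delta(\lambda,\Psi)$ like $c_\delta(\lambda)$, with $\Psi$ in place of $\Phi_\mu$. It depends on $\lambda$ only through $\pm\sW(\lambda+\rho)+pX^*$.
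\item We write $\Zb=W(k)$, $\Fr$ for the absolute Frobenius, and $(-)^{(p)}$ for base change along the Frobenius of $k$.
\end{itemize}

\section{Representations of a parabolic subgroup with abelian unipotent radical}\label{sec-rep}

In this section $G$ is a connected reductive group over $k$, and $p>n=\dim G^{\ad}$. Let $Q=MU$ be the parabolic subgroup attached to a noncentral minuscule cocharacter, so that $U$ is abelian. Let $\Phi_U$ be the set of roots in $\fu$, and let $d=\#\Phi_U$. Fix a Borel subgroup $B\subset Q$, whose roots we call positive. Let $\omega=\det\fu^*$, a character of $Q$.

\subsection{Standard facts}\label{ss-facts}
We shall use the following.
\begin{enumerate}
\item One has $2d<n$ and $|\wedge^j\fu|\leq2d$; in particular $|\omega|\leq n$. For $\alpha,\beta\in\Phi_U$ one has $\pr{\beta}{\alpha}\geq0$, because $\alpha+\beta$ is neither zero nor a root.

\item Modules $Y$ over $Q$ are equivalent to $G$-equivariant vector bundles $\cY$ on $G/Q$. The bundle $\cO(1)$ attached to $\omega$ is very ample, and $H^i(\cO(m))=0$ for $i>0$ and $m\geq0$ by Kempf's theorem \cite[II.4.5]{Jan03}. Filtering $Y$ by characters of $B$ shows that $|H^0(G/Q,\cY)|\leq|Y|$.

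\item Let $E$ be the simple $G$-module of lowest weight $\omega$. Projection to the lowest weight space gives an exact sequence of $Q$-modules
\begin{equation}\label{eq-E}
0\longrightarrow R\longrightarrow E\otimes\omega^{-1}\longrightarrow k\longrightarrow0.
\end{equation}
The lowest weight line generates $E$ under $U$. Hence every weight of $R$ is a nonempty sum of elements of $\Phi_U$. One has $|E|\leq n$ and $|R|\leq2n$.

\item Let $H$ be $G$ or $M$. If $L_H(\kappa)$ is a composition factor of $L_H(\kappa')\otimes Y$, then
\[
\kappa+\rho\in\sW_H(\kappa'+\rho+\nu)+pX^*
\]
for a weight $\nu$ of $Y$. This follows from the linkage principle and the formula for the product of a Weyl character with $\operatorname{ch}Y$ \cite[II.6.17, II.5.8]{Jan03}.

\item For $\chi,\chi'\in X^*+\rho$, write $\chi\sim\chi'$ if $\chi'\in\sW_M\chi+pX^*$. We call the class of $\kappa+\rho$ the \emph{label} of $L_M(\kappa)$. Since $p>n$, the Harish-Chandra isomorphism holds for $U(\fg)^G$ and for $\mathfrak Z=U(\fm)^M$ \cite[\S9]{Jan98}. In particular $\mathfrak Z$ acts on two simple $M$-modules by the same character if and only if they have the same label.
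\end{enumerate}

\subsection{Resolutions by twisted \texorpdfstring{$G$}{G}-modules}\label{ss-res}
Recall that a coherent sheaf $\cF$ is $m$-regular if $H^i(\cF(m-i))=0$ for all $i>0$.

\begin{lem}\label{lem-reg}
Let $r\geq1$ be an integer, and let $Y$ be a $Q$-module with $|Y|\leq r$. Then $\cY$ is $4dr$-regular.
\end{lem}
\begin{proof}
Let $q:U^-Q\to Q$ be the projection from the big cell. It trivializes $\cY$ over $U^-Q/Q$. The function $s=(\omega\circ q)^{-1}$ is a global section of $\cO(1)$. We claim that the matrix coefficients of $s^rq^{\pm1}$ on $Y$ are regular on $G$.

The divisors outside the big cell are the closures of $B^-\dot s_\alpha B$ for the simple roots $\alpha\in\Phi_U$. For such an $\alpha$, the multiplication map $B^-\times\mathrm{SL}_2\times B\to G$ is smooth at $(1,\dot s_\alpha,1)$. Also $q(b^-xb)=m(b^-)q(x)b$, where $m(b^-)\in M$ is the Levi component. It therefore suffices to check the claim on $\mathrm{SL}_2$. A matrix with first row $(y,z)$ has $q=\alpha^\vee(y)u_\alpha(z/y)$. The coefficient of this element from weight $\kappa$ to weight $\kappa'=\kappa+j\alpha$ is a constant multiple of
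\[
z^j\,y^{\pr{\kappa+\kappa'}{\alpha}/2}.
\]
The exponent of $y$ is at least $-r$, and $s$ is a positive power of $y$. This proves the claim for $q$. The claim for $q^{-1}$ follows by considering $Y^*$.

Thus multiplication by $s^{2r}$ factors as $\cY(m-2r)\to Y\otimes\cO(m-r)\to\cY(m)$. For $m\geq r$ it is therefore zero on $H^i$ for $i>0$. The same holds for every $G$-translate of $s$. Choose $d+1$ translates with no common zero. The Koszul complex of their $2r$-th powers is a left resolution of $\cY(m)$, whose $j$-th term, for $j\geq1$, is a sum of copies of $\cY(m-2rj)$.

We show by descending induction on $i\in[1,d]$ that $H^i(\cY(m))=0$ for $m\geq r+4r(d-i)$. For $j\geq2$ we have $2j\leq4(j-1)$, so $H^{i+j-1}(\cY(m-2rj))=0$, by induction or because $i+j-1>d$. Hence $H^i(\cY(m-2r))^{d+1}\to H^i(\cY(m))$ is surjective. We have just seen that it is zero, so the induction is complete. Finally, $4dr-i\geq r+4r(d-i)$ for $i\geq1$.
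\end{proof}

\begin{prop}\label{prop-res}
Let $r\geq n$ be an integer, and let $Y$ be a $Q$-module with $|Y|\leq r$. There is an exact sequence of $Q$-modules
\[
0\to Y\to V_0\otimes\omega^{e_0}\to\dots\to V_d\otimes\omega^{e_d}
\]
in which the $V_j$ are $G$-modules, $|V_j|\leq4n^2r$ and $0\leq e_j\leq3nr$.
\end{prop}
\begin{proof}
Put $e_j=4dr+jd$ and $\cF_0=\cY^\vee$. Suppose that $\cF_j$ is an $e_j$-regular equivariant bundle, as is true for $j=0$ by Lemma \ref{lem-reg}. Put $V_j^*=H^0(\cF_j(e_j))$. By Mumford's regularity theorem we get an exact sequence
\[
0\to\cF_{j+1}\to V_j^*\otimes\cO(-e_j)\to\cF_j\to0,
\]
and the map $V_j^*\otimes H^0(\cO(d-1))\to H^0(\cF_j(e_j+d-1))$ is surjective. With Kempf's theorem, this gives $H^1(\cF_{j+1}(e_{j+1}-1))=0$. For $2\leq i\leq d$, both $H^{i-1}(\cF_j(e_j+d-i))$ and $H^i(\cO(d-i))$ vanish. Hence $\cF_{j+1}$ is $e_{j+1}$-regular, and the construction continues. Dualizing gives the required sequence.

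For $j\leq d$ we have $e_j\leq5dr\leq3nr$. By \S\ref{ss-facts}(2), $|V_0|\leq r+e_0n$ and $|V_{j+1}|\leq|V_j|+dn$. So $|V_j|\leq r+e_jn\leq4n^2r$.
\end{proof}

\subsection{The Lie algebra complex}\label{ss-lie}
For a $Q$-module $Y$, let $C(Y)=Y\otimes\wedge^\bullet\fu^*$ be the Chevalley--Eilenberg complex. It is a complex of $Q$-modules in degrees $0,\dots,d$. We view $M$-modules $L$ as $Q$-modules, so that $C(Y\otimes L)=C(Y)\otimes L$.

\begin{lem}\label{lem-dec}
There is a finite decomposition $C(Y)\cong\bigoplus_\chi C(Y)_\chi$ in $D^b(Q)$, indexed by labels, with the following properties.
\begin{enumerate}
\item The functor $Y\mapsto C(Y)_\chi$ takes short exact sequences to distinguished triangles.
\item All composition factors of the cohomology of $C(Y)_\chi$ have label $\chi$.
\item If $L(\lambda)$ is a simple $G$-module and $C(L(\lambda))_\chi\neq0$, then $\chi\in\sW(\lambda+\rho)+pX^*$.
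\item For an $M$-module $L$, the object $C(Y\otimes L)_\chi$ is a direct summand of $\bigoplus_\nu C(Y)_{\chi-\nu}\otimes L$, where $\nu$ runs over the weights of $L$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $Y'=Y\otimes\omega$. Then $C(Y)[d]$ is the homology complex $\wedge^\bullet\fu\otimes Y'$. Its inclusion into the homology complex
\[
\widetilde C=U(\fm)\otimes\wedge^\bullet\fq\otimes Y'
\]
is a quasi-isomorphism, because both compute $k\otimes^L_{U(\fu)}Y'=U(\fm)\otimes^L_{U(\fq)}Y'$. The inclusion is $Q$-equivariant when $Q$ acts on $U(\fm)$ by conjugation. Left multiplication by $U(\fm)$ on $\widetilde C$ induces the usual action of $\fm$ on $H_\bullet(\fu,Y')$, which is the derivative of the action of $M$. The subalgebra $\mathfrak Z$ commutes with $Q$.

Define $C(Y)_\chi[d]$ to be the localization of $\widetilde C$ at the maximal ideal of $\mathfrak Z$ given by $\chi$. It is a complex of rational $Q$-modules, exact in $Y$. Since $\widetilde C$ has finite dimensional homology, it maps quasi-isomorphically to the sum of its finitely many localizations that are not acyclic. This gives the decomposition, (1) and (2).

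Part (3) is the argument of Casselman--Osborne \cite{CO75}. Each $z\in U(\fg)^G$ is congruent modulo $\fu U(\fg)$ to an element $\gamma(z)\in\mathfrak Z$. On
\[
H_\bullet(\fu,L(\lambda))=\operatorname{Tor}_\bullet^{U(\fg)}\bigl(U(\fg)/\fu U(\fg),L(\lambda)\bigr),
\]
the element $z$ acts through the first argument as $\gamma(z)$, and through the second by the infinitesimal character of $L(\lambda)$. Under the Harish-Chandra isomorphisms, $\gamma$ is the inclusion of the $\sW$-invariants into the $\sW_M$-invariants, up to the usual shift by $\omega/2$. After the twist by $\omega$, this is the assertion.

For (4), write $C(Y)\otimes L=C'\oplus C''$, where $C'$ is the sum of those $C(Y)_{\chi'}\otimes L$ with $\chi'\sim\chi-\nu$ for some weight $\nu$ of $L$. By \S\ref{ss-facts}(4), the cohomology of $C''$ has no composition factor of label $\chi$. So the inclusion of the summand $C(Y\otimes L)_\chi$, followed by projection to $C''$, is zero on cohomology. Therefore the composite $C(Y\otimes L)_\chi\to C'\to C(Y\otimes L)_\chi$ is the identity on cohomology, and is an isomorphism.
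\end{proof}

\subsection{Counting walls}\label{ss-walls}
A \emph{wall} is a hyperplane $\pr{x}{\alpha}=jp$ in $X^*\otimes\mathbb R$, with $\alpha\in\Phi$ and $j\in\Z$.

\begin{lem}\label{lem-wall}
Let $\chi\in X^*+\rho$, and let $\nu$ be a nonempty sum of elements of $\Phi_U$. Suppose that $\chi'=\chi-\nu$ lies in $\sW\chi+pX^*$. Then $\pr{\chi'}{\alpha}<jp<\pr{\chi}{\alpha}$ for some $\alpha\in\Phi_U$ and $j\in\Z$.
\end{lem}
\begin{proof}
The group $X^*/\Z\Phi$ has no $p$-torsion, and $\nu\in\Z\Phi$. So $\chi$ and $\chi'$ are conjugate under the affine Weyl group $\sW\ltimes p\Z\Phi$.

Move $\chi$ and $\chi'$ slightly towards each other, and then translate both by the same much smaller generic vector. This produces alcoves $A$ and $A'$ with $\chi\in\overline A$ and $\chi'\in\overline{A'}$, such that the walls separating $A$ from $A'$ are those strictly separating $\chi$ from $\chi'$. A product $w$ of reflections in these walls sends $A$ to $A'$. Since $\overline{A'}$ is a fundamental domain, $w\chi=\chi'$.

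If all these walls belonged to roots of $M$, then $\nu$ would lie in the span of those roots, which is false. So one of them belongs to some $\alpha\in\Phi_U$. The inequalities have the stated direction by \S\ref{ss-facts}(1).
\end{proof}

\begin{prop}\label{prop-walk}
Let $N\geq n^2$ be an integer. Put $a=19nN$ and $\delta=20n^2N$, and assume $p>2\delta$. Let $(\cH^i)_{i\in\Z}$ be a cohomological functor on $D^b(Q)$. Suppose that
\begin{equation}\label{eq-hyp}
\cH^i(V\otimes L\otimes\omega^{-a})=0\quad\text{for } i<d
\end{equation}
whenever $V$ is a $G$-module with $|V|\leq Np+an$ and $L$ is an $M$-module with $|L|\leq n^2$. Then, for every dominant $\lambda$ with $|\lambda|\leq Np$,
\[
\cH^i\bigl(C(L(\lambda))\bigr)=0\quad\text{for } 0\leq i<d-c_\delta(\lambda,\Phi_U).
\]
\end{prop}
\begin{proof}
Suppose that $\cH^i(C(L(\lambda)))\neq0$ with $0\leq i<d$. For $t=0,1,\dots$ we construct a simple $G$-module $V_t$, an $M$-module $L_t$, a point $\chi_t\in X^*+\rho$, and integers $a_t,b_t\geq0$ with $a_t+b_t=t$, such that
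\begin{equation}\label{eq-state}
\cH^{i+b_t}\bigl(C(V_t)_{\chi_t}\otimes L_t\otimes\omega^{-a_t}\bigr)\neq0,\qquad|V_t|\leq Np+a_tn,\qquad|L_t|\leq2nb_t.
\end{equation}
We start with $V_0=L(\lambda)$, $L_0=k$ and a suitable $\chi_0$.

Given the data at time $t$, the sequence \eqref{eq-E} yields a distinguished triangle
\[
C(V_t\otimes E\otimes\omega^{-1})_{\chi_t}\longrightarrow C(V_t)_{\chi_t}\longrightarrow C(V_t\otimes R)_{\chi_t}[1].
\]
Tensor it with $L_t\otimes\omega^{-a_t}$ and apply $\cH^{i+b_t}$. One of the two outer terms gives a nonzero group. We use Lemma \ref{lem-dec}(1) to pass to a composition factor, and then apply Lemma \ref{lem-dec}(4).

\emph{Step of the first kind.} If the left term gives a nonzero group, we obtain \eqref{eq-state} at time $t+1$ with $V_{t+1}$ a composition factor of $V_t\otimes E$, and with
\[
\chi_{t+1}=\chi_t+\omega,\qquad L_{t+1}=L_t,\qquad(a_{t+1},b_{t+1})=(a_t+1,b_t).
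\]

\emph{Step of the second kind.} Otherwise there are a composition factor $L$ of $R$ and a weight $\nu$ of $L$ such that \eqref{eq-state} holds at time $t+1$ with $V_{t+1}=V_t$, and with
\[
\chi_{t+1}=\chi_t-\nu,\qquad L_{t+1}=L_t\otimes L,\qquad(a_{t+1},b_{t+1})=(a_t,b_t+1).
\]
In this case $C(V_t)_{\chi_t}$ and $C(V_t)_{\chi_{t+1}}$ are both nonzero. By Lemma \ref{lem-dec}(3) and Lemma \ref{lem-wall}, there is a root $\alpha_t\in\Phi_U$ such that a multiple of $p$ lies strictly between $\langle\chi_{t+1},\alpha_t^\vee\rangle$ and $\langle\chi_t,\alpha_t^\vee\rangle$.

Stop at the first time when $a_t=a$ or $b_t=d-i$. Suppose that $a_t=a$ and $b_t<d-i$. The complex $C(V_t)\otimes L_t\otimes\omega^{-a}$ lies in nonnegative degrees. Its terms satisfy \eqref{eq-hyp}, since $|\wedge^j\fu^*\otimes L_t|\leq n+2nd\leq n^2$. This contradicts \eqref{eq-state}. So we stop after exactly $d-i$ steps of the second kind and fewer than $a$ steps of the first kind.

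Each step subtracts from $\chi_t$ a sum of elements of $\Phi_U$, because $-\omega$ is such a sum. Hence, for every $\alpha\in\Phi_U$, the sequence $\pr{\chi_t}{\alpha}$ is nonincreasing. Its total decrease is at most $an+2nd\leq\delta<p$. It follows that the $d-i$ roots $\alpha_t$ are distinct, and that each $\langle\chi_0,\alpha_t^\vee\rangle$ is within $\delta$ of a multiple of $p$. Since $\chi_0\in\sW(\lambda+\rho)+pX^*$, we get $c_\delta(\lambda,\Phi_U)\geq d-i$.
\end{proof}

\section{Vanishing theorems for canonical extensions and local systems}\label{sec-geom}

\subsection{Hodge-type compactifications in characteristic \texorpdfstring{$p$}{p}}\label{ss-hodge}
Until the end of \S\ref{ss-comp}, the datum $(G,X)$ is of Hodge type, $G^{\ad}$ is $\Q$-simple, $p>n$, and $K^p$ is sufficiently small. Choose a smooth projective refinement of a cone decomposition induced from a smooth projective one for a Siegel embedding. Let $\cS$ be the resulting smooth projective compactification over $\Zb$ of the integral canonical model \cite{Kis10,Mad19}. We arrange that its boundary is a relative simple normal crossings divisor.

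Let $S$ be the special fiber and $D$ its boundary. Write $\Omega^j=\Omega^j_S(\log D)$, $\cT=(\Omega^1)^\vee$ and $\cK=\Omega^d$. The canonical extension $\mathscr E^{\mathrm{can}}$ is a $\G$-torsor on $\cS$ with an integrable log connection; see \cite[\S4.3]{Mad19} and \cite{Wu26}. Let $\cE$ be its restriction to $S$.

Let $P\subset\G_k$ be the parabolic subgroup of the Hodge filtration, with Levi subgroup $M_0$, unipotent radical $U_0$ and opposite $P^-$. Put $Q=(P^-)^{(p)}=MU$. It is a parabolic subgroup of $\G_k$ to which Section \ref{sec-rep} applies. Let $F:M_0\to M$ be the relative Frobenius.

\begin{prop}\label{prop-geom}\leavevmode
\begin{enumerate}
\item The Hodge filtration is a reduction $\cE_P$ of $\cE$ to $P$. The Kodaira--Spencer map $\cT\to\cE_P\times^P\fg/\fp$ is an isomorphism.
\item The conjugate filtration is a horizontal reduction $\cE_Q$ of $\cE$ to $Q$, and $\cE_Q/U\cong\Fr^*(\cE_P/U_0)$.
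\item The $p$-curvature of $\cE$ is an isomorphism $\Fr^*\cT\to\cE_Q\times^Q\fu$.
\item The line bundle on $S$ attached to any character of $\G_k$ is torsion.
\item The bundle $\cK$ is nef. There is an effective $\Q$-divisor $\Delta$ supported on $D$, with $\lfloor\Delta\rfloor=0$, such that $\cK-\Delta$ is ample.
\end{enumerate}
\end{prop}
\begin{proof}
The two reductions and the isomorphism in (2) form the $G$-zip on $S$ constructed in \cite[\S6.2]{GK19}; see also \cite{And23}. The conjugate filtration is the image of Frobenius, so it is horizontal.

The Hodge filtration and the Kodaira--Spencer map are defined on $\cS$. The latter is an isomorphism away from the boundary, by the description of the complete local rings in \cite[\S1.5, \S2.3]{Kis10}. It is an isomorphism on the generic fiber by \cite[Prop.~3.4]{Mum77}. Its determinant is thus invertible outside codimension $2$, hence everywhere. This proves (1) and (2).

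By (2), $\Fr^*(\cE_P\times^P\fg/\fp)=\cE_Q\times^Q\fu$. Under this identification, Katz's theorem \cite[Thm.~3.2]{Kat72} for the universal abelian scheme says that the $p$-curvature on $S\setminus D$ is, up to sign, the Frobenius pullback of the Kodaira--Spencer map. The identity extends to $S$ by density, so (1) gives (3).

If $\kappa$ is a character of $\G_k$, then $\kappa$ and $\kappa\circ F$ define isomorphic line bundles by (2). Since $F-1$ is invertible on the rational character group, (4) follows.

For (5), let $V$ be a $\Q$-representation of $G$ that is nontrivial on $G^{\der}$. The line bundle $\bigotimes_i(\det\operatorname{gr}^iV)^{\otimes i}$ comes from a character whose restriction to the derived group is dual to $\mu$ under the trace form of $V$ (compare \cite{Gol19}). On each geometric simple factor, this form is a positive rational multiple of the Killing form. The multiples agree, because the Galois group permutes the factors transitively. Apply this to the adjoint and the symplectic representation. By (1) and (4), $\cK$ is numerically a positive multiple of the Hodge line bundle, which is nef.

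On the Siegel compactification, the Hodge bundle minus a suitable small effective divisor, supported on the whole boundary, is ample \cite[V.5.8]{FC90}. The compactification for the induced cone decomposition is finite over it. The refinement carries a relatively ample divisor supported on the boundary. Pulling back and adding a small multiple of this divisor gives $\Delta$.
\end{proof}

For a $P$-module $W$ and a $Q$-module $Y$, put
\[
\sA(W)=\cE_P\times^PW,\qquad\sB(Y)=\cE_Q\times^QY.
\]
Both are exact tensor functors, and $\sB(Y)$ carries an integrable log connection. For a $\G_k$-module $V$, the bundle $\sA(V)=\sB(V)$ is the canonical extension. We write $H^i_{\dR}(S,V)$ for its log de Rham cohomology. For an $M_0$-module $W$ and an $M$-module $L$, Proposition \ref{prop-geom} gives
\begin{equation}\label{eq-dict}
\Fr^*\sA(W)=\sB(W^{(p)}),\quad\sB(L)=\sA(L\circ F),\quad\sB(\omega)=\cK^p,\quad\Omega^j=\sA\bigl(\wedge^j(\fg/\fp)^*\bigr).
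\end{equation}
Note that $|W^{(p)}|=|W|$, whereas $|L\circ F|=p|L|$.

\subsection{A Kodaira-type theorem}\label{ss-kodaira}

\begin{prop}\label{prop-kodaira}
Assume $p\geq10n^2$. Let $r\geq n$ and $m>6nr$ be integers, and let $W$ be a $P$-module with $|W|\leq r$. Then $H^i(S,\sA(W)\otimes\cK^{-m})=0$ for $i<d$.
\end{prop}
\begin{proof}
Put $D_s=\lfloor p^s\Delta\rfloor$, so that $D_0=0$ and $\lfloor D_{s+1}/p\rfloor=D_s$. Call a triple $(s,r,m)$ \emph{bad} if
\[
H^i\bigl(S,\sA(W)\otimes\cK^{-m}(D_s)\bigr)\neq0
\]
for some $i<d$ and some $P$-module $W$ with $|W|\leq r$. The point is that Frobenius multiplies $m$ by about $p$, but multiplies $r$ only by a constant.

\emph{Step 1: if $(s,r,m)$ is bad and $r\geq n$, then $(s+1,5n^2r,m')$ is bad for some $m'\geq p(m-3nr)$.}

We may take $W$ simple, hence an $M_0$-module. The pair $(S,D)$ lifts to $\Zb$ and $p>d$, so $\cO_S$ is a direct summand of $\Fr_*\Omega^\bullet$ in the derived category \cite[\S4.2]{DI87}. The inclusion $\Omega^\bullet(pD_s)\subset\Omega^\bullet(D_{s+1})$ is a quasi-isomorphism, because the coefficients of $D_{s+1}-pD_s$ lie in $[0,p-1]$ \cite[Lem.~3.3]{Har98}. Thus $\cO_S(D_s)$ is a direct summand of $\Fr_*(\Omega^\bullet(D_{s+1}))$. The projection formula and \eqref{eq-dict} give a $j\geq0$ with
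\[
H^{i-j}\bigl(S,\sB(W^{(p)})\otimes\Omega^j\otimes\cK^{-pm}(D_{s+1})\bigr)\neq0.
\]
Resolve $W^{(p)}$ by Proposition \ref{prop-res}. By dimension shifting, there is an $l\geq0$ with
\[
H^{i-j-l}\bigl(S,\sB(V_l)\otimes\Omega^j\otimes\cK^{-p(m-e_l)}(D_{s+1})\bigr)\neq0.
\]
Since $V_l$ is a $\G_k$-module, $\sB(V_l)\otimes\Omega^j=\sA(W')$ for a $P$-module with $|W'|\leq4n^2r+n\leq5n^2r$. This proves Step 1.

Suppose now that the proposition fails, so that $(0,r,m)$ is bad. Iterating Step 1 gives bad triples $(s,r_s,m_s)$ for all $s$, with
\[
r_s=(5n^2)^sr=o(p^s),\qquad m_s\geq p^s\Bigl(m-3nr\sum_{t\geq0}(5n^2/p)^t\Bigr)\geq p^s.
\]

\emph{Step 2: these triples cannot be bad for large $s$.}

Let $\pi:Z\to S$ be the quotient of $\cE_P$ by a Borel subgroup of $P$. Then $R\pi_*\cO_Z=\cO_S$, and $\pi^*\sA(W)$ is filtered by the line bundles $\cO(\kappa)$ attached to the weights of $W$. So there are weights $\kappa_s$ with $|\kappa_s|\leq r_s$ such that
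\[
\cL_s=\cO(\kappa_s)\otimes\pi^*\bigl(\cK^{-m_s}(D_s)\bigr)
\]
has nonzero cohomology in some degree less than $d$. By Proposition \ref{prop-geom}(4), the numerical class of $\cL_s^{-1}$ is
\begin{equation}\label{eq-class}
(m_s-p^s)\,\pi^*\cK+p^s\,\pi^*(\cK-\Delta)+o(p^s).
\end{equation}

Fix a very ample bundle $\mathcal A$ on $Z$. Containing a given subvariety of positive dimension imposes more than $e$ conditions on hypersurfaces of degree $e$. So we may cut $Z$ repeatedly by general hypersurfaces of large degree, each time lowering the dimension of every fiber over $S$. This gives Cohen--Macaulay subschemes $Z=Z_0\supset\dots\supset Z_f$, with $Z_f$ of pure dimension $d$ and finite over $S$.

On $Z_f$ the class $\pi^*(\cK-\Delta)$ is ample and $\pi^*\cK$ is nef. By \eqref{eq-class}, Fujita's vanishing theorem \cite{Fuj83} and Serre duality, for large $s$ we have
\begin{equation}\label{eq-fujita}
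H^i(Z_j,\cL_s\otimes\mathcal A^{-t})=0\qquad\text{for all } i<d \text{ and } t\geq0
\end{equation}
when $j=f$. Suppose that \eqref{eq-fujita} holds for $j$, and that $Z_j$ is cut out in $Z_{j-1}$ by a section of $\mathcal A^e$. Then $H^i(Z_{j-1},\cL_s\otimes\mathcal A^{-t-e})$ surjects onto $H^i(Z_{j-1},\cL_s\otimes\mathcal A^{-t})$ for $i<d$ and $t\geq0$. These groups vanish for large $t$, so \eqref{eq-fujita} holds for $j-1$. The case $j=t=0$ contradicts the choice of $\cL_s$.
\end{proof}

\subsection{Log de Rham cohomology}\label{ss-dr}
The functor $\sB$ extends to all rational $Q$-modules. Composing it with log de Rham hypercohomology gives a cohomological functor $\cH^i$ on $D^b(Q)$. For a $\G_k$-module $V$ we have $\cH^i(V)=H^i_{\dR}(S,V)$.

\begin{lem}\label{lem-lift}
For every $\G_k$-module $V$, the projection $C(V)\to V$ induces surjections $\cH^i(C(V))\to\cH^i(V)$.
\end{lem}
\begin{proof}
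Let $\mathcal D$ be the enveloping algebra of the Lie algebroid $\cT$. Modules over $\mathcal D$ are $\cO_S$-modules with an integrable log connection. The Spencer resolution of $\cO_S$ identifies the $i$-th log de Rham cohomology group of such a module $\cV$ with $\operatorname{Hom}_{D(\mathcal D)}(\cO_S,\cV[i])$.

The $p$-curvature $\psi:\cV\to\cV\otimes\Fr^*\Omega^1$ is horizontal and functorial, and satisfies $\psi\wedge\psi=0$. Thus
\[
\Theta(\cV)=(\cV\otimes\Fr^*\Omega^\bullet,\psi)
\]
is an exact functor from $\mathcal D$-modules to bounded complexes of $\mathcal D$-modules. It induces an endofunctor of $D(\mathcal D)$, with a natural transformation $\varepsilon:\Theta\to\mathrm{id}$ given by projection to degree $0$.

The module $\cO_S$ has zero $p$-curvature, so $\varepsilon_{\cO_S}$ has a section $\iota$. For any class $x:\cO_S\to\cV[i]$ we get
\[
x=x\circ\varepsilon_{\cO_S}\circ\iota=\varepsilon_{\cV[i]}\circ\Theta(x)\circ\iota.
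\]
Hence $x$ lifts to $\Theta(\cV)$. By Proposition \ref{prop-geom}(3), $\Theta(\sB(V))=\sB(C(V))$ as complexes of $\mathcal D$-modules, compatibly with the projections.
\end{proof}

\begin{thm}\label{thm-dr}
Let $N\geq n^2$ be an integer, let $\delta=20n^2N$, and let $\lambda$ be dominant with $|\lambda|\leq Np$. Then
\[
H^i_{\dR}(S,L(\lambda))=0\quad\text{for } i<d-c_\delta(\lambda,\Phi_U).
\]
\end{thm}
\begin{proof}
If $p\leq2\delta$, then $c_\delta=d$ and there is nothing to prove. Assume $p>2\delta$. By Lemma \ref{lem-lift} and Proposition \ref{prop-walk}, it suffices to check \eqref{eq-hyp}, with $a=19nN$.

By \eqref{eq-dict}, each term of the de Rham complex of $\sB(V\otimes L\otimes\omega^{-a})$ has the form $\sA(W)\otimes\cK^{-pa}$, where
\[
|W|\leq(Np+an)+pn^2+n\leq3Np.
\]
Here we used $an+n\leq\delta<p$. Since $pa>6n\cdot3Np$, Proposition \ref{prop-kodaira} shows that no term has cohomology below degree $d$. This gives \eqref{eq-hyp}.
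\end{proof}

\subsection{Passage to Betti cohomology}\label{ss-comp}
Let $\widehat\cS$ be the $p$-adic completion of $\cS$, with the log structure of the boundary, and let $\Ainf=W(\cO_{\mathbb C_p}^\flat)$. We use two results.
\begin{enumerate}
\item (Inoue \cite{Ino25a}.) There is an exact tensor functor $\Lambda\mapsto\mathcal M(\Lambda)$ from $\G$-representations on finite free $\Z_p$-modules to log prismatic $F$-crystals in vector bundles on $\widehat\cS$. The \'etale realization of $\mathcal M(\Lambda)$ is the Kummer \'etale extension of the local system $\Lambda$. Away from the boundary, $\mathcal M$ is the functor of Imai--Kato--Youcis \cite{IKY23}.

\item (Diao--Duan--Yao \cite[\S\S1--3]{DDY26}.) Over $\cO_{\mathbb C_p}$, such a crystal $\mathcal M$ defines a relative log Breuil--Kisin--Fargues module. Its cohomology $R\Gamma_{\Ainf}(\mathcal M)$ is a perfect complex of $\Ainf$-modules, functorial in $\mathcal M$. Its base change along $\theta:\Ainf\to\cO_{\mathbb C_p}$ is the log de Rham cohomology of the de Rham realization of $\mathcal M$. The derived Frobenius invariants of its base change to $W(\mathbb C_p^\flat)$ are the Kummer \'etale cohomology of the \'etale realization.
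\end{enumerate}
Kummer \'etale cohomology of the compactification is Betti cohomology of $\Sh_K$. Since $\mathbb C_p^\flat$ is algebraically closed, Lang's theorem turns the last statement into a natural isomorphism
\begin{equation}\label{eq-etale}
R\Gamma_{\Ainf}(\mathcal M(\Lambda))\otimes^L_{\Ainf}W(\mathbb C_p^\flat)\cong R\Gamma(\Sh_K,\Lambda)\otimes_{\Z_p}W(\mathbb C_p^\flat).
\end{equation}

\begin{lem}\label{lem-real}
The de Rham realization of $\mathcal M$ is $\mathscr E^{\mathrm{can}}$ with its log connection.
\end{lem}
\begin{proof}
The realization is obtained by evaluating the crystalline realization on $\widehat\cS$. It is a $\G$-torsor with a log connection, and it is algebraic because $\cS$ is proper.

On the generic fiber, both torsors are the image of the Kummer \'etale local system under the functor $D_{\dR,\log}$ of \cite{DLLZ23}. For $\mathcal M$, this holds because its \'etale and crystalline realizations are associated \cite{Ino25b}. For $\mathscr E^{\mathrm{can}}$, it follows from \cite[Thm.~5.3.1]{DLLZ23} and the nilpotence of the residues on both sides. For Hodge type, that identification comes from the de Rham comparison for the universal abelian scheme.

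By the comparison with Lovering's crystals in \cite{IKY23}, the same identification is integral on the formal complement of the boundary. So the isomorphism of torsors is defined outside codimension $2$ in the regular scheme $\cS$. It extends because $\G$ is affine.
\end{proof}

\begin{prop}\label{prop-comp}
Let $V$ be a $\G_k$-module. If $H^i_{\dR}(S,V)=0$ for $i<t$, then $H^i(\Sh_K,V)=0$ for $i<t$.
\end{prop}
\begin{proof}
Choose a model $V'$ of $V$ over a finite field $\F_q\subset k$, and put $\Z_q=W(\F_q)$. By \cite[\S2.2]{Ser68} there is an exact sequence $0\to\Lambda_1\to\Lambda_0\to V'\to0$ of $\G_{\Z_q}$-modules with $\Lambda_0$ and $\Lambda_1$ finite free. View the $\Lambda_j$ as $\Z_p$-representations of $\G$ with an action of $\Z_q$.

The embedding $\Z_q\subset\Zb\subset\Ainf$ defines an idempotent of $\Z_q\otimes_{\Z_p}\Ainf$. It cuts out a direct summand $\mathbf K_j$ of $R\Gamma_{\Ainf}(\mathcal M(\Lambda_j))$. Let $\mathbf K$ be the cone of $\mathbf K_1\to\mathbf K_0$. It is a perfect complex over the local ring $\Ainf$.

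By Lemma \ref{lem-real}, $\mathbf K\otimes^Lk$ is the log de Rham cohomology of the complex $[\Lambda_1\otimes_{\Z_q}k\to\Lambda_0\otimes_{\Z_q}k]$. This complex of $\G_k$-modules has cohomology $V$ in degrees $-1$ and $0$. So $\mathbf K\otimes^Lk$ has no cohomology below degree $t-1$. Hence $\mathbf K$ is represented by a complex of finite free modules in degrees $\geq t-1$.

Therefore $H^i(\mathbf K\otimes^LW(\mathbb C_p^\flat))$ is zero for $i<t-1$ and has no $p$-torsion for $i=t-1$. By \eqref{eq-etale} this group is $H^i(\Sh_K,V')\otimes_{\F_q}\mathbb C_p^\flat$, which is killed by $p$. So it vanishes for all $i<t$.
\end{proof}

\subsection{Abelian-type Shimura varieties}\label{ss-ab}
\subsubsection{Statement of main theorem}
We return to the setting of the introduction: $(G,X)$ is any datum of abelian type, and $K=\G(\Z_p)K^p$ is any neat level.

\begin{thm}\label{thm-main}
Let $V$ and $\delta$ be as in one of the following cases.
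\begin{enumerate}
\item $V=L(\lambda)$ is a simple $\G^c_k$-module with $|\lambda|\leq Np$ for an integer $N\geq n^2$, and $\delta=20n^2N$.
\item $V$ is a Serre weight of type $\lambda$, and $\delta=21n^4$.
\end{enumerate}
Then $H^i(\Sh_K,V)=0$ for $i<d-c_\delta(\lambda)$, and $H^i_c(\Sh_K,V)=0$ for $i>d+c_\delta(\lambda)$.
\end{thm}

When the derived group is not simply connected, a Serre weight need not be algebraic. The next lemma deals with this.

\begin{lem}\label{lem-serre}
Let $H$ be a connected reductive group over $\F_p$ with $p>n=\dim H^{\ad}>0$, and let $\sigma$ be an irreducible $k$-representation of $H(\F_p)$. Then the pullback of $\sigma$ to $H^{\scn}(\F_p)$ is $L(\lambda)$ for a $p$-restricted $\lambda$. Moreover, $\sigma$ is a direct summand of the restriction of an $H_k$-module $V$ such that $|V|\leq n^2p$, and such that every composition factor $L(\lambda')$ of $V$ satisfies $c_\delta(\lambda',\Psi)\leq c_{\delta+1}(\lambda,\Psi)$ for all $\delta$ and $\Psi$.
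\end{lem}
\begin{proof}
Choose a central extension $\widetilde H\to H$ by a torus $T'$, with $\widetilde H^{\der}$ simply connected. It is surjective on $\F_p$-points by Lang's theorem. By Steinberg's theorem \cite[Appendix]{Her09}, $\sigma$ is the restriction to $\widetilde H(\F_p)$ of a simple module $L(\lambda)$ with $\lambda$ restricted. This module stays simple on $H^{\scn}(\F_p)$, which gives the first assertion.

Let $F$ be the Frobenius endomorphism. The character $\lambda|_{T'}$ is trivial on $T'(\F_p)$, so it equals $\nu\circ F-\nu$ for a character $\nu$ of $T'$. Extend $\nu$ to a maximal torus. After changing it by an element of the root lattice, we may assume that it is dominant with $|\nu|\leq1$. Then $\dim L(\nu)$ divides $\#\sW$, and so is prime to $p$. The module
\[
V=L(\lambda)\otimes L(\nu)\otimes(L(\nu)^*\circ F)
\]
is trivial on $T'$. Its restriction to $\widetilde H(\F_p)$ is $\sigma\otimes\operatorname{End}L(\nu)$, which has $\sigma$ as a direct summand. We have $|V|\leq(p-1)n+1+p\leq n^2p$. The weights of the last tensor factor lie in $pX^*$, so the final assertion follows from \S\ref{ss-facts}(4).
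\end{proof}

\subsubsection{Proof of main theorem}
We may assume $d>0$ and $p>2\delta$. The integer $c_\delta$ is the same for $V$ and $V^*$. By Poincar\'e duality, it is therefore enough to treat $H^i$.

Suppose first that we are in the setting of \S\ref{ss-hodge}. The local systems $L(\lambda)$ and $L(\lambda)^{(p)}=L(\lambda^{(p)})$ differ by an automorphism of $k$, so they have the same Betti numbers. Up to sign and the action of $\sW$, the set $\Phi_U$ is the Frobenius conjugate of $\Phi_\mu$. Thus $c_\delta(\lambda^{(p)},\Phi_U)=c_\delta(\lambda)$. Case (1) now follows from Theorem \ref{thm-dr} and Proposition \ref{prop-comp}, applied to $L(\lambda^{(p)})$. Case (2) follows from case (1) with $N=n^2$ and Lemma \ref{lem-serre}.

Now let $(G,X)$ be of abelian type. By \cite[Lem.~2.2.6]{Kis10}, every component of $\Sh_K$ has the form $\Gamma\backslash X^+$, where $\Gamma\subset\G^c(\Z_{(p)})$ is the image of $G(\Q)_+\cap gKg^{-1}$ for some $g\in G(\mathbb A_f^p)$. Its cohomology is the group cohomology $H^*(\Gamma,V)$.

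Apply \cite[Lem.~3.4.13]{Kis10} to each $\Q$-simple factor of the adjoint datum. We obtain Hodge-type data $(G_j,X_j)$, unramified at $p$ and with $G_j^{\ad}$ simple over $\Q$, and a central isogeny $\prod_jG_j^{\der}\to G^{\der}$. Choose the reductive models $\G_j$ that correspond to the hyperspecial point defining $\G$, so that the isogeny extends over $\Z_{(p)}$.

The image of $\Gamma$ in $G^{\ad}(\mathbb A_f^p)$ has compact closure. So there are arbitrarily small neat levels $K_j=\G_j(\Z_p)K_j^p$ that are normalized by $\Gamma$. The group $\Gamma_j=G_j(\Q)_+\cap K_j$ lies in $G_j^{\der}(\Q)$, because it is neat and arithmetic subgroups of $G_j/G_j^{\der}$ are finite. For small $K_j^p$, the product $\Gamma'=\prod_j\Gamma_j$ therefore embeds in $\Gamma$ as a normal subgroup.

As a representation of $\Gamma'$, $V$ is an external tensor product $\boxtimes_jV_j$. In case (1), $V_j$ is a simple $\G^{\der}_{j,k}$-module, and it extends to a simple $\G_{j,k}$-module. In case (2), $V_j$ is an irreducible representation of $\G_j^{\der}(\F_p)$. It extends to $\G_j(\F_p)$, since by Lemma \ref{lem-serre} the irreducible representations of the latter group stay irreducible on the former.

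The Hodge-type case gives $H^i(\Gamma_j,V_j)=0$ for $i<d_j-c_\delta(\lambda_j)$, because the constant for $G_j$ is at most $\delta$. Both $d$ and $c_\delta$ are additive over the factors. By the K\"unneth formula, $H^i(\Gamma',V)=0$ for $i<d-c_\delta(\lambda)$. The Hochschild--Serre spectral sequence for $\Gamma'\subset\Gamma$ gives the same vanishing for $\Gamma$. \qed

\subsection{Consequences and sharpness}\label{ss-cons}

\begin{cor}\label{cor-int}
Let $N\geq n^2$, $|\lambda|\leq Np$ and $c=c_{20n^2N}(\lambda)$. Let $\Lambda$ be a $\G^c$-stable $\Zb$-lattice in the irreducible representation of highest weight $\lambda$. Then $H^i(\Sh_K,\Lambda)=0$ for $i<d-c$, and $H^{d-c}(\Sh_K,\Lambda)$ is torsion free. Moreover, $H^i_c(\Sh_K,\Lambda)=0$ for $i>d+c$, and every class in $H^{d+c}_c(\Sh_K,\Lambda/p)$ lifts to $H^{d+c}_c(\Sh_K,\Lambda)$.
\end{cor}
\begin{proof}
Every composition factor $L(\lambda')$ of $\Lambda/p$ has $|\lambda'|\leq|\lambda|$ and is linked to $\lambda$, so it has the same value of $c$. Hence the vanishing in Theorem \ref{thm-main}(1) holds for $\Lambda/p$. Conclude by the long exact sequences for multiplication by $p$ and Nakayama's lemma.
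\end{proof}

For a fixed neat $K$, our hypotheses hold at all but finitely many primes. Let $\Sh_K(p)$ and $r_j$ be as in Theorem B.

\begin{cor}\label{cor-betti}
For $1\leq j\leq d$, we have $\dim H^{d-j}(\Sh_K(p),\F_p)=O(p^{-r_j}\cdot\#\G^c(\F_p))$ as $p\to\infty$.
\end{cor}
\begin{proof}
We have $H^*(\Sh_K(p),k)=H^*(\Sh_K,k[\G^c(\F_p)])$. Since $\Sh_K$ has the homotopy type of a finite complex, $\dim H^i(\Sh_K,\sigma)=O(\dim\sigma)$. By Theorem \ref{thm-main}(2), only the composition factors whose type satisfies $c_\delta(\lambda)\geq j$ contribute in degree $d-j$. It suffices to show that they account for a proportion $O(p^{-r_j})$ of the dimension of the regular representation. The kernel of $\G^{\scn}(\F_p)\to\G^c(\F_p)$ has bounded order, so we may check this for $\G^{\scn}(\F_p)$.

Let $\ell$ be the rank of $\G^{\scn}$. A restricted weight with $c_\delta(\lambda)\geq j$ lies on one of boundedly many affine subspaces of codimension $r_j$. So there are $O(p^{\ell-r_j})$ such weights.

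The multiplicity of $L(\lambda)$ in the regular representation is the dimension of its projective cover. For large $p$, this is at most the corresponding number for the restricted enveloping algebra \cite[Ch.~10]{Hum06}. That algebra is filtered by baby Verma modules, each of dimension $p^{(n-\ell)/2}$ and each occurring $p^{(n-\ell)/2}$ times. By linkage, at most $\#\sW$ of the highest weights give modules containing $L(\lambda)$. So each $\lambda$ accounts for dimension $O(p^{n-\ell})$. The total is $O(p^{n-r_j})$, while $\#\G^{\scn}(\F_p)\sim p^n$.
\end{proof}

\begin{rk}\label{rk-sharp}
Let $\delta=21n^4$. Suppose that $\pr{\lambda}{\alpha}$ is either $0$ or greater than $\delta$ for each simple root $\alpha$, and that $|\lambda+\rho|<p-\delta$. Then the walls within $\delta$ of $\lambda+\rho$ belong exactly to the roots orthogonal to $\lambda$. So the range in Theorem A coincides with \eqref{eq-vz}.

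For example, take a lattice in $SU(a,b)$, and let $\lambda$ be the highest weight of $\operatorname{Sym}^l$ with $l>\delta$. Then $d=ab$ and $d-c_\delta(\lambda)=\min(a,b)$. Theta series give cocompact congruence lattices with nonzero complex cohomology in this degree and with these coefficients \cite[Ch.~VIII]{BW00}. By universal coefficients, the mod $p$ cohomology is then nonzero in the same degree. So for these lattices and all large $p$, the bound of Theorem A is attained.
\end{rk}

\end{document}
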